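\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{problem}{Realization Problem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cmain}[main]{Corollary}
\newtheorem{qmain}[main]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Op}{\mathcal O}
\newcommand{\Isom}{\operatorname{Isom}}

\begin{document}

\title[Generalized polygons at infinity]{Generalized polygons, Gromov products, and boundaries of proper CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
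We determine which irreducible spherical buildings of rank two bound a proper CAT(0) space. They are the boundaries of symmetric spaces and of proper Euclidean buildings. Leeb proved this for spaces with extendable geodesics. We assume neither extendability nor the existence of any isometry. Every proper action on the space then gives a proper action on the model. The cocompact case answers a question left open by Cavallucci, Lytchak and Stadler.

The proof rests on a notion of Gromov product for compact generalized polygons. We show that a connected polygon with a Gromov product is Moufang, and that a totally disconnected one bounds a Euclidean building made of extremal functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Buildings at infinity}

By a \emph{model space} we mean a symmetric space of noncompact type or a proper Euclidean building. The Tits boundary of a model space is a spherical building, and the cone topology makes it a compact building. Leeb \cite{Leeb} proved a converse: a proper, \emph{geodesically complete} CAT(0) space whose Tits boundary is a thick irreducible building of rank at least two is a model space.

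If geodesics need not extend, no such statement can hold for the space itself. For instance, we may attach a segment of length $\sqrt n$ at distance $n$ along a ray, for every $n$, without changing the boundary. The meaningful question concerns the boundary.

\begin{problem}
Which thick irreducible compact buildings of rank at least two are boundaries of proper CAT(0) spaces?
\end{problem}

From rank three on, every infinite such building bounds a model space, by Tits' Moufang theorem and \cite{GKVW}. In rank two the buildings are the generalized polygons, and exotic compact polygons abound. We solve the problem in this remaining case.

\begin{main}\label{thm:A}
Let $X$ be a proper CAT(0) space whose Tits boundary $\Delta$ is a thick irreducible spherical building of rank two. Then $\Delta$, with its cone topology, is the boundary of a model space $Y$ of rank two. The action of $\Isom(X)$ on $\Delta$ extends to a continuous proper isometric action on $Y$.
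\end{main}

The group $\Isom(X)$ may be trivial, and no bound on the local geometry of $X$ is assumed. Here are two direct consequences.

\begin{cmain}\label{cor:B}\
\begin{enumerate}
\item A compact polygon with connected panels which is not Moufang bounds no proper CAT(0) space. This applies to all non-classical compact connected projective planes \cite{Salzmann} and to the non-Moufang Ferus--Karcher--M\"unzner quadrangles \cite{Thorbergsson}.
\item A group acting properly on a space $X$ as in Theorem~\ref{thm:A} acts properly on a model space of rank two.
\end{enumerate}
\end{cmain}

For cocompact actions we recover the metric up to a bounded error.

\begin{cmain}\label{cor:C}
If a group $\Gamma$ acts geometrically on a space $X$ as in Theorem~\ref{thm:A}, then it acts geometrically on $Y$. After rescaling $Y$, the difference $d_X(o,\gamma o)-d_Y(y,\gamma y)$ is bounded in $\gamma\in\Gamma$, for any $o\in X$ and $y\in Y$.
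\end{cmain}

The first assertion is the rank two case of \cite[Corollary~2]{CLSb}, which is left open there.

\subsection{Gromov products on polygons}

We retain very little of the space $X$. Let $b_v$ be the Busemann function of a vertex $v$ of the $m$-gon $\Delta$, and let $c=2\cos(\pi/m)$. For opposite vertices $v,u$, and for two neighbours $v,w$ of a vertex $x$, put
\begin{equation}\label{eq:GR}
G(v,u)=\inf_X\,(b_v+b_u),\qquad R_x(v,w)=\inf_X\,(b_v+b_w-c\,b_x).
\end{equation}
These infima are attained on flats, which forces linear relations along every apartment. We call a pair of continuous functions with these relations a \emph{Gromov product} (Definition~\ref{def:GP}). Theorem~\ref{thm:A} is deduced from the following characterization.

\begin{main}\label{thm:D}
For a compact generalized polygon $\Delta$, the following are equivalent:
\begin{enumerate}
\item $\Delta$ is the boundary of a proper CAT(0) space;
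\item $\Delta$ admits a Gromov product;
\item $\Delta$ is the boundary of a model space.
\end{enumerate}
\end{main}

The main tool is an explicit distance $D$ between pointed apartments. It satisfies the triangle inequality up to an additive constant, which only depends on the hyperbolicity of the panels (Proposition~\ref{pro:triangle}). For totally disconnected panels the constant is zero, and we obtain a Euclidean building. For connected panels, the uniformity of the constant replaces the compactness that a cocompact group would provide. It shows that certain projectivities are unipotent (Proposition~\ref{pro:unipotent}), and this leads to the Moufang property.

A Gromov product forces the groups of projectivities to have locally compact closures. We do not know whether this weaker property suffices.

\begin{qmain}
Let $\Delta$ be a compact quadrangle or hexagon with connected panels, whose groups of projectivities have locally compact closures. Is $\Delta$ Moufang?
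\end{qmain}

\medskip
\textbf{Organization of the article:}
Section~\ref{s:context} describes earlier work and states the results we rely on. Gromov products are defined in Section~\ref{s:GP}, where we also construct them on CAT(0) boundaries. Section~\ref{s:panels} identifies the panels, and Section~\ref{s:distance} introduces the distance $D$. Theorem~\ref{thm:D} is proved in Section~\ref{s:td} for totally disconnected panels and in Section~\ref{s:conn} for connected ones. Section~\ref{s:isom} deduces Theorem~\ref{thm:A} and Corollary~\ref{cor:C}.

\tableofcontents

\section{Motivations and earlier results}\label{s:context}

\subsection{Motivations}\

\noindent\textbf{(I)} \emph{Rank rigidity.} Cavallucci, Lytchak and Stadler proved rank rigidity for geodesically complete spaces with a geometric action \cite{CLSa}. In \cite{CLSb} they adapt the proof to spaces which are not geodesically complete: in the absence of a rank one axis, the Tits boundary is a join or an irreducible building. They obtain a model space when this building has rank at least three. Together with their results, Corollary~\ref{cor:C} shows that an infinite CAT(0) group has a rank one axis, or acts geometrically on a product of two unbounded spaces or on a higher rank model space.

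\medskip
\noindent\textbf{(II)} \emph{Non-extendable geodesics.} Geodesic completeness is lost on passing to convex subsets, and a large isometry group does not restore it \cite{MonodPy}. Caprace and Monod \cite{CM} obtained Moufang buildings at infinity without it, assuming a cocompact amenable group of isometries.

\medskip
\noindent\textbf{(III)} \emph{Recognizing classical polygons.} Burns and Spatzier \cite{BS} recognize the boundaries of symmetric spaces from their automorphisms. For compact connected planes there is also a criterion in terms of projectivities, due to L\"owen and Strambach, see \cite{Salzmann}. Tits \cite{Tits86} showed that the panels at infinity of a Euclidean building carry trees invariant under projectivities, and Van Maldeghem and Struyve built Euclidean buildings from polygons with valuations \cite{VM,SVM}. Gromov products on the boundaries of model spaces were studied by Beyrer \cite{Beyrer}.

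\medskip
Several ideas below come from earlier work. The study of panels through their holonomy follows Leeb. The functions $\hat b$ of Section~\ref{s:distance} imitate the extremal functions which form the injective hull of Isbell and Dress \cite{Isbell,Dress}. Dress and Terhalle \cite{DT} described buildings of type $\widetilde A$ in this way. The finiteness argument in Lemma~\ref{lem:montel} is the classical one for holomorphic sections on a compact manifold.

\subsection{Results we use}

The terminology is recalled in Section~\ref{s:GP}.

\begin{theorem}[{\cite[Proposition~2.1 and Addendum~1.3]{Leeb}}]\label{thm:leeb}
In a proper CAT(0) space, a round sphere of the Tits boundary which bounds no hemisphere is the boundary of a flat. Every automorphism of the compact building at infinity of an irreducible higher rank symmetric space is induced by a unique isometry.
\end{theorem}

\begin{theorem}[\cite{CD}, \cite{CCMT}]\label{thm:CCMT}
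Let a non-compact, second countable, locally compact group $H$ act continuously, faithfully and transitively on an infinite compact metrizable space $\Pi$, and properly on triples of distinct points. Then $\Pi$ is equivariantly homeomorphic to $\partial Z$, where $Z$ is a locally finite tree or a rank one symmetric space on which $H$ acts properly and cocompactly. In the second case $H$ contains $\Isom(Z)^\circ$.
\end{theorem}

\begin{theorem}\label{thm:polygons}\
\begin{enumerate}
\item \cite{Knarr90} If the panels of a compact $m$-gon are spheres of positive dimension, then $m\in\{3,4,6\}$. If $m=6$, they all have the same dimension, which is $1$, $2$ or $4$.
\item \cite{Ronan}, \cite[\S6.3]{VM} A hexagon in which all vertices of one type are regular is Moufang.
\item \cite{BS}, \cite{GKVW} A compact Moufang polygon with connected panels is the boundary of a symmetric space of rank two.
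\end{enumerate}
\end{theorem}

\section{Compact polygons and Gromov products}\label{s:GP}

\subsection{Polygons}

Our reference is \cite[Chapter~1]{VM}. A \emph{generalized $m$-gon}, $m\geq3$, is a bipartite graph $\Delta$ of diameter $m$ and girth $2m$, with all valences at least $3$. Its edges are \emph{chambers}, and its $2m$-cycles are \emph{apartments}. Vertices at distance $m$ are \emph{opposite}. When we speak of angles, edges have length $\pi/m$. Any two chambers lie in an apartment and have a common opposite chamber. A non-backtracking path of length $m+1$ lies in a unique apartment. Every vertex has an opposite in every apartment.

The \emph{panel} $\Pi_x$ is the set of neighbours of $x$. Let $x,y$ be opposite and $w\in\Pi_x$. There is a unique geodesic from $x$ to $y$ through $w$. We denote its vertex following $w$ by $s_y(w)$, and its vertex preceding $y$ by $w^*$. The bijection $[x,y]\colon\Pi_x\to\Pi_y$, $w\mapsto w^*$, is a \emph{perspectivity}. The compositions of an even number of perspectivities which lead from $\Pi_x$ to itself form the group $P_x$ of \emph{even projectivities}. It is $2$-transitive \cite{Knarr88}.

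The vertex $x$ is \emph{regular} if, for $y,y'$ opposite to $x$, the maps $s_y,s_{y'}$ coincide as soon as they agree at two points. The polygon is \emph{Moufang} if, for every geodesic of length $m$, the automorphisms fixing pointwise the panels of its interior vertices act transitively on the apartments containing it.

A polygon is \emph{compact} if the vertices of each type form a compact metrizable space, and adjacency is a closed relation. Let $\V$ be the disjoint union of these two spaces. The distance on $\V$ is lower semicontinuous. So being at distance $m$, or at distance $m-1$, is an open condition. By uniqueness, a geodesic of length $m-1$ depends continuously on its endpoints. In particular $s_y(w)$ and $w^*$ are continuous in $(x,y,w)$.

\subsection{Gromov products}

Put $c=2\cos(\pi/m)$ and $e_j=(\cos\frac{j\pi}m,\sin\frac{j\pi}m)$, so that $e_{j-1}+e_{j+1}=c\,e_j$.

\begin{definition}\label{def:GP}
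A \emph{Gromov product} on a compact $m$-gon consists of two continuous functions with values in $[-\infty,\infty)$:
\begin{itemize}
\item a symmetric function $G$ on $\V\times\V$, finite exactly on opposite pairs;
\item a function $R_x(v,w)$ of $x\in\V$ and $v,w\in\Pi_x$, symmetric in $v,w$, and finite exactly when $v\neq w$.
\end{itemize}
We require that on each apartment $A=(x_j)_{j\in\Z/2m}$ there is a real function $b$ such that, for all $j$,
\begin{equation}\label{eq:pos}
\begin{aligned}
b(x_j)+b(x_{j+m})&=G(x_j,x_{j+m}),\\
b(x_{j-1})+b(x_{j+1})-c\,b(x_j)&=R_{x_j}(x_{j-1},x_{j+1}).
\end{aligned}
\end{equation}
Such a function is a \emph{position} on $A$.
\end{definition}

The solutions of the homogeneous recurrence are the \emph{linear} functions $x_j\mapsto\langle a,e_j\rangle$. Thus the second set of equations in \eqref{eq:pos} implies the first, and the positions on $A$ form a Euclidean plane. Translation by $a\in\R^2$ subtracts $\langle a,e_j\rangle$ from $b(x_j)$. A position is determined by its two values on any chamber, and these are arbitrary.

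Let $\A$ be the set of pairs (numbered apartment, position). By continuity of $G$ and $R$, it is closed in $\V^{2m}\times\R^{2m}$. So \emph{a subset of $\A$ on which the positions are bounded is relatively compact}.

For $v\in\Pi_x$ and $a,a'\in\Pi_x\setminus\{v\}$, put
$$\delta_{x,v}(a,a')=\exp\big(R_x(a,a')-R_x(a,v)-R_x(a',v)\big).$$

\begin{lemma}\label{lem:persp}
Let $x,y$ be opposite. There is a real function $\tau=\tau_{x,y}$ on $\Pi_x$, continuous in $(x,y,w)$, such that for all $v,w\in\Pi_x$
\begin{align}
G(v,w^*)&=R_x(v,w)+\tau(w),\label{eq:one}\\
R_y(v^*,w^*)+c\,G(x,y)&=R_x(v,w)+\tau(v)+\tau(w).\label{eq:two}
\end{align}
Moreover, let $u\in\Pi_x$, and let $y'\neq y$ be a neighbour of $u^*$ opposite to $x$. Then there is $\lambda>0$ such that
\begin{equation}\label{eq:three}
\delta_{w,x}\big(s_y(w),s_{y'}(w)\big)=\lambda\,e^{cR_x(w,u)}\qquad\text{for all }w\in\Pi_x\setminus\{u\}.
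\end{equation}
\end{lemma}

\begin{proof}
Put $\tau(w)=b(w^*)-b(w)+c\,b(x)$, where $b$ is a position on an apartment containing $x,y,w$. On the geodesic from $x$ to $y$ through $w$, two such positions differ by a linear function. Since $e_{m-1}-e_1+ce_0=0$, the number $\tau(w)$ is well defined. For $v\neq w$, both \eqref{eq:one} and \eqref{eq:two} follow from \eqref{eq:pos} on the apartment through $x,y,v,w$. For $v=w$ both sides are $-\infty$. Continuity follows from \eqref{eq:one}.

Let $L=u^*$, and let $z$ be the neighbour of $L$ closest to $x$. The perspectivity $[w,L]$ sends $x,s_y(w),s_{y'}(w)$ to $z,y,y'$. By \eqref{eq:two}, the logarithm of the left side of \eqref{eq:three} is
$$\log\delta_{L,z}(y,y')+2\tau_{w,L}(x)-c\,G(w,L).$$
On the apartment through $x,y,u,w$ we find
$$\tau_{w,L}(x)-c\,G(w,L)=b(z)-b(x)-c\,b(L)=R_L(z,y)-G(x,y),$$
which does not depend on $w$. Finally $G(w,L)=R_x(w,u)+\tau_{x,y}(u)$.
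\end{proof}

\subsection{Boundaries of CAT(0) spaces}

Let $X$ be a proper CAT(0) space whose Tits boundary is a generalized $m$-gon $\Delta$. Normalize Busemann functions by $b_\xi(o)=0$ for a fixed $o\in X$. We use freely that $b_\xi(z)$ is jointly continuous, that the Tits angle $\angle$ is lower semicontinuous, and that $b_\xi$ has asymptotic slope $-\cos\angle(\xi,\eta)$ along rays to $\eta$, see \cite{BH}.

Let $\F$ be the space of isometric embeddings $f\colon\R^2\to X$ whose rays in the directions $e_j$ end at vertices $x_j(f)$. By Theorem~\ref{thm:leeb}, every numbered apartment arises in this way.

\begin{prop}\label{pro:cat0}
The cone topology makes $\Delta$ a compact polygon, and \eqref{eq:GR} defines a Gromov product on it. The map $\F\to\A$ sending $f$ to the position $x_j(f)\mapsto b_{x_j(f)}(f(0))$ is continuous, proper and onto.
\end{prop}

\begin{proof}
Let vertices $v_n$ of one type converge to $\xi$, and let $\eta$ be an antipode of $\xi$. Then $\angle(v_n,\eta)\to\pi$. These angles take finitely many values, so they are eventually equal to $\pi$. Hence $\eta$ is a vertex, and $\xi$ is a vertex of the type of $v_n$. Adjacency is closed by semicontinuity of $\angle$. So $\Delta$ is compact, and $f\mapsto f(0)$ is a proper map $\F\to X$.

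If $v,u$ are not opposite, then $b_v+b_u\to-\infty$ along a ray to their midpoint. Similarly $2b_v-c\,b_x\to-\infty$ along a ray to $v$, for $v\in\Pi_x$. Now let $f\in\F$ and $z\in X$. The function $d(z,f(a))^2-|a|^2$ is convex in $a\in\R^2$. Hence so is the positively homogeneous function
$$B(a)=\lim_{t\to\infty}\frac{d(z,f(ta))^2-t^2|a|^2}{2t},$$
and $B(e_j)=b_{x_j(f)}(z)-b_{x_j(f)}(f(0))$. The inequalities $B(e_j)+B(-e_j)\geq0$ and $B(e_{j-1})+B(e_{j+1})\geq cB(e_j)$ show that the infima \eqref{eq:GR} for vertices of $f$ are attained at $f(0)$. This gives \eqref{eq:pos}. Translating $f$, we obtain every position.

Let apartments $A_n$ converge to an apartment $A$, and put $h_n=\max_{v\in A_n}b_v$ and $h=\max_{v\in A}b_v$. Every point of $\Delta$ makes an angle larger than $\pi/2$ with a vertex of $A$. So the sublevel sets of the convex function $h$ contain no ray, and are bounded. Since $h_n\to h$ locally uniformly and $h_n(o)=0$, convexity gives:
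\begin{itemize}
\item[$(*)$] for each $M\geq0$, the sets $\{h_n\leq M\}$ lie in a common ball for large $n$.
\end{itemize}
The projection $p_n$ of $o$ to a flat bounded by $A_n$ satisfies $h_n(p_n)\leq h_n(o)=0$. So the points $p_n$ are bounded.

The functions $G$ and $R$ are upper semicontinuous, being infima of continuous functions. Consider a sequence of arguments converging to one at which the value is finite. We can place them in apartments $A_n$ converging to an apartment. For $(x_n,v_n,w_n)$, take the apartment through these vertices and a fixed vertex opposite to $\lim x_n$. For $(v_n,u_n)\to(v,u)$, take the apartment through $v_n,u_n$ and the images under $[u,v_n]$ of two fixed neighbours of $u$. The infima are attained at the bounded points $p_n$, which proves lower semicontinuity. Finally, $(*)$ shows that $\F\to\A$ is proper.
\end{proof}

This proves $(1)\Rightarrow(2)$ in Theorem~\ref{thm:D}, and $(3)\Rightarrow(1)$ is trivial. Until the end of Section~\ref{s:conn}, $\Delta$ is a compact polygon with a Gromov product.

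\section{Panels}\label{s:panels}

We now show that each panel looks like the boundary of a tree or of a rank one symmetric space. Two functions $R,R'$ on pairs of distinct points are \emph{equivalent} if $R'(a,b)=R(a,b)+\eta(a)+\eta(b)$ for some function $\eta$. Let $H_x$ be the closure of $P_x$ in the homeomorphism group of $\Pi_x$. By \eqref{eq:two}, it preserves the equivalence class of $R_x$.

\begin{prop}\label{pro:panels}
There is $K\geq0$ such that for every $x$ and all $v,v',w,w'\in\Pi_x$,
\begin{multline}\label{eq:four}
R_x(v,v')+R_x(w,w')\\
\leq K+\max\{R_x(v,w)+R_x(v',w'),\ R_x(v,w')+R_x(v',w)\}.
\end{multline}
Moreover, one of the following holds.
\begin{enumerate}
\item All panels are totally disconnected, and we can take $K=0$.
\item Every panel $\Pi_x$ is the boundary of a rank one symmetric space $Z$, with $\Isom(Z)^\circ\leq H_x\leq\Isom(Z)$. The function $R_x$ is equivalent to $-\kappa(\cdot|\cdot)$, where $\kappa>0$ and $(\cdot|\cdot)$ is the usual Gromov product on $\partial Z$.
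\end{enumerate}
\end{prop}

\begin{proof}
Inequality \eqref{eq:four} only depends on the equivalence class of $R_x$. By \eqref{eq:two}, it thus only depends on the type of $x$. Fix $x$ and drop it from the notation. For $h\in H$ we have
$$R(ha,hb)=R(a,b)+\sigma(h,a)+\sigma(h,b),$$
where $\sigma$ is a cocycle. It is continuous, since it can be solved for using three points.

If $\Pi$ is finite, then averaging over $H$ makes $R$ equivalent to an invariant function. This function is constant by $2$-transitivity, so \eqref{eq:four} holds with $K=0$.

Let $\Pi$ be infinite. Then $H$ is not compact, as it is transitive on distinct pairs. Suppose that $h_n\in H$ maps a convergent sequence of distinct triples to another one, both limits being distinct triples. Then $\sigma(h_n,\cdot)$ is bounded at the points of these triples. Any $z\in\Pi$ is uniformly far from one of them, say $a_n$, so
$$\sigma(h_n,z)=R(h_nz,h_na_n)-R(z,a_n)-\sigma(h_n,a_n)$$
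is bounded above uniformly. As $e^R$ is continuous and vanishes exactly on the diagonal, the maps $h_n$ are equicontinuous. So are their inverses. Hence $H$ is locally compact and acts properly on triples, and Theorem~\ref{thm:CCMT} gives a space $Z$.

Let $\sigma_0$ be the cocycle of $R_0=-(\cdot|\cdot)$. On the stabilizer $H_a$, both $\sigma(\cdot,a)$ and $\sigma_0(\cdot,a)$ are continuous homomorphisms, and the second is a non-zero multiple of the Busemann character. On $H_{a,b}$ this character has compact kernel and non-trivial closed image. So $\sigma(\cdot,a)=\kappa\sigma_0(\cdot,a)$ on $H_{a,b}$, for some $\kappa\in\R$. If $h\in H_a$ and $t\in H_{a,b}$ is hyperbolic, then $t^nh$ is hyperbolic for large $n$, hence conjugate in $H_a$ into $H_{a,b}$. So the equality holds on all of $H_a$. By transitivity, $\sigma-\kappa\sigma_0$ is a coboundary. Thus $R-\kappa R_0$ is equivalent to an invariant function, which is constant. We have $\kappa>0$ because $R(a,b)+R(a',b')-R(a,a')-R(b,b')$ tends to $-\infty$ as $b\to a$. Now \eqref{eq:four} follows from the hyperbolicity of $Z$, with $K=0$ for a tree.

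It remains to exclude that $\Pi_x$ is a connected sphere while the panels $\Pi_w$, $w\in\Pi_x$, are totally disconnected. In that case, let $y,y',u$ be as in \eqref{eq:three}, so that $s_y$ and $s_{y'}$ agree only at $u$. For $w$ near $u$, transport $s_y(w)$ and $s_{y'}(w)$ to the panel of a fixed vertex opposite to $u$. We get continuous maps from a connected neighbourhood of $u$ to a totally disconnected space. They are constant, so $s_y=s_{y'}$ near $u$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:dense}
For $a\in\Pi_x$, the stabilizer $(P_x)_a$ is dense in $(H_x)_a$.
\end{lemma}

\begin{proof}
Chains of opposite vertices form $\sigma$-compact spaces, so $P_x$ is $\sigma$-compact. By transitivity and Baire's theorem, there is a compact $Q\subset P_x$ with $Qa=\Pi_x$. Let $h_n\in P_x$ converge to $h\in(H_x)_a$. Write $h_na=q_na$ with $q_n\in Q$, and assume $q_n\to q$. Then $qa=a$, and the elements $qq_n^{-1}h_n\in(P_x)_a$ converge to $h$.
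\end{proof}

\section{The distance between positions}\label{s:distance}

Let $b,b'$ be positions on apartments $A,A'$. Define
$$\hat b(v)=\max_{u\in A}\big(G(v,u)-b(u)\big),\qquad D(b,b')=\max_{u\in A,\,u'\in A'}\big(G(u,u')-b(u)-b'(u')\big).$$
The function $\hat b\colon\V\to\R$ is continuous and extends $b$. The function $D$ is symmetric, and $D(b,b')=\max_{A'}(\hat b-b')$.

\begin{lemma}\label{lem:fold}\
\begin{enumerate}
\item Translating $b$ and $b'$ by the same distance towards a common vertex of $A$ and $A'$ does not increase $D(b,b')$.
\item Suppose that $A$ and $A'$ contain a chamber $\{x,v\}$ on which $b=b'$, and that the other neighbours $a\in A$ and $a'\in A'$ of $x$ are distinct. Then $D(b,b')\geq h$, where
$$h=2b(v)-c\,b(x)+\log\delta_{x,v}(a,a').$$
\item If moreover $A$ and $A'$ share the geodesic of length $m$ starting with $x,v$, and $h\leq0$, then $D(b,b')=0$.
\end{enumerate}
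\end{lemma}

\begin{proof}
(1) Let $z$ be the common vertex. The term of an opposite pair $u,u'$ has slope $\cos\angle(u,z)+\cos\angle(u',z)$. This is at most $0$, since the two angles add up to at least $\pi$.

(2) By \eqref{eq:pos} we have $h=R_x(a,a')-b(a)-b'(a')+c\,b(x)$. Let $y\in A$ be opposite to $x$. By \eqref{eq:one} and the definition of $\tau$, the term of the pair $u=a^*$, $u'=a'$ equals $h$.

(3) The positions agree on the common geodesic, so the term of an opposite pair meeting it is $0$. Any other opposite pair lies in the third apartment $A''$, which is the union of the halves of $A$ and $A'$ through $a$ and $a'$. Let $b''$ be the position on $A''$ equal to $b$ on the first half. On the second half, $b'-b''$ is linear, vanishes at $x$, and equals $-h\geq0$ at $a'$. So it is non-negative there, and $G(u,u')=b(u)+b''(u')\leq b(u)+b'(u')$.
\end{proof}

The next proposition is the key estimate.

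\begin{prop}\label{pro:triangle}
There is $K'\geq0$, equal to $0$ if $K=0$, such that for all positions $b,b',b''$ and all vertices $v,u$:
\begin{enumerate}
\item $G(v,u)\leq\hat b(v)+\hat b(u)+K'$;
\item $|\hat b(v)-\hat b'(v)|\leq D(b,b')+K'$;
\item $D(b,b'')\leq D(b,b')+D(b',b'')+K'$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that for distinct $v,v'\in\Pi_x$,
\begin{equation}\label{eq:adm}
\hat b(v)+\hat b(v')-c\,\hat b(x)\geq R_x(v,v')-K.
\end{equation}
Choose $y\in A$ with $\hat b(x)=G(x,y)-b(y)$. Write its neighbours in $A$ as $w^*,w'^*$ with $w,w'\in\Pi_x$, labelled so that the first term realizes the maximum in \eqref{eq:four}. Using \eqref{eq:one}, \eqref{eq:four}, \eqref{eq:two} and \eqref{eq:pos} in turn, we get
\begin{align*}
\hat b(v)+\hat b(v')&\geq G(v,w^*)+G(v',w'^*)-b(w^*)-b(w'^*)\\
&\geq R_x(v,v')-K+R_x(w,w')+\tau(w)+\tau(w')-b(w^*)-b(w'^*)\\
&=R_x(v,v')-K+c\,G(x,y)-c\,b(y).
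\end{align*}
This is \eqref{eq:adm}.

Now let $v=x_0$ and $u=x_m$ be opposite in an apartment $(x_j)$ with a position $b_0$. Put $g_j=\hat b(x_j)-b_0(x_j)$. By \eqref{eq:adm}, we have $g_{j-1}+g_{j+1}-cg_j\geq-K$. So (1) follows from the identity
\begin{equation}\label{eq:sine}
\sin\tfrac\pi m\,(g_0+g_m)=\sum_{j=1}^{m-1}\sin\tfrac{j\pi}m\,(g_{j-1}+g_{j+1}-cg_j).
\end{equation}
By (1), for $u'\in A'$ we have $G(v,u')-b'(u')\leq\hat b(v)+D(b,b')+K'$. This gives (2) by symmetry, and (2) gives (3).
\end{proof}

\section{Totally disconnected panels}\label{s:td}

In this section $K=K'=0$. Let $Y$ be the set of all functions $\hat b$. By Proposition~\ref{pro:triangle}, we have $\hat b=\hat b'$ if and only if $D(b,b')=0$. For an apartment $A$, let $Y_A\subset Y$ be the image of its plane of positions.

Number each apartment so that $x_0$ has a fixed type. The identifications of $\R^2$ with the planes $Y_A$ form an atlas. Its structure group $W$ consists of the isometries of $\R^2$ whose linear part preserves $\{e_{2j}\}$.

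\begin{lemma}\label{lem:charts}
Let $A$ be an apartment and $C$ a chamber.
\begin{enumerate}
\item $Y_A$ is a finite union of closed convex pieces. Each lies in a plane $Y_{A'}$ with $C\subset A'$, and the change of charts on it is given by an element of $W$.
\item If $A$ and $A'$ contain $C$, then $Y_A\cap Y_{A'}$ contains a sector pointing to $C$.
\item An element $y\in Y$ lies in $Y_A$ as soon as $y(u)+y(\bar u)\leq G(u,\bar u)$ for two adjacent vertices $u$ of $A$, where $\bar u\in A$ is opposite to $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\{x,a'\}$ be the first chamber outside $A$ on a shortest gallery from $A$ to $C$. Let $v,a$ be the neighbours of $x$ in $A$. Each of the two halves of $A$ starting at $x$ extends to an apartment containing $a'$. The two corresponding functions $h$ of Lemma~\ref{lem:fold} add up to $0$. So $Y_A$ is the union of two half-planes, each contained in the plane of an apartment closer to $C$. We conclude by induction.

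(2) We can pass from $A$ to $A'$ by such changes, each keeping a half-apartment which contains $C$ and lengthening the path shared with $A'$. At each step the half-plane $\{h\leq0\}$ contains a sector pointing to $C$.

(3) Apply \eqref{eq:sine} to the four halves of $A$ determined by the two opposite pairs. All terms on the right are non-negative by \eqref{eq:adm}, so they vanish. Hence $b'=y|_A$ is a position. Writing $y=\hat b$, we get $D(b,b')=0$.
\end{proof}

\begin{theorem}\label{thm:td}
The space $Y$ is a proper Euclidean building with boundary $\Delta$. The map $\A\to Y$, $b\mapsto\hat b$, is continuous and proper.
\end{theorem}

\begin{proof}
By \cite[Th\'eor\`eme~1.21]{Parreau}, a set with such an atlas is a Euclidean building if the following four conditions hold.

\emph{Any two points lie in a chart.} Let $y,y'\in Y$ and $g=y-y'$. By compactness, some chamber $C=\{v,w\}$ maximizes $|g(v)+g(w)|$. We may assume that $g(v)+g(w)\geq0$. Choose $A\supset C$ with $y\in Y_A$. Then
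$$y(v)+y(\bar v)=G(v,\bar v)\leq y'(v)+y'(\bar v),$$
so $g(\bar v)\leq-g(v)$. Likewise $g(\bar w)\leq-g(w)$. By maximality, these are equalities. So $y'\in Y_A$ by Lemma~\ref{lem:charts}(3).

\emph{Two charts meet in a closed convex set, on which they differ by an element of $W$.} For each $u$, the function $b\mapsto\hat b(u)$ is convex on the plane of $A$. The set $I=Y_A\cap Y_{A'}$ is defined by the inequalities $\hat b(u)+\hat b(\bar u)\leq G(u,\bar u)$ for $u\in A'$. So it is closed and convex. On $I$ these are equalities, so the functions $\hat b(u)$, and hence the change of charts, are affine. Apply Lemma~\ref{lem:charts}(1) to a chamber of $A'$. One of the pieces has non-empty interior in $I$, and on it the change of charts is given by an element of $W$. The same is then true on $I$.

\emph{Any two sectors have subsectors in a common chart.} This follows from Lemma~\ref{lem:charts}(2), using an apartment which contains both chambers.

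\emph{The Euclidean distances in the charts satisfy the triangle inequality.} For a chamber $C=\{x_0,x_1\}$, define $r_C\colon Y\to\R^2$ by $y(x_i)=-\langle r_C(y),e_i\rangle$ for $i=0,1$. This map is isometric on $Y_A$ when $C\subset A$. By Lemma~\ref{lem:charts}(1), it is $1$-Lipschitz on every $Y_A$. So the metric $d(y,y')=\sup_C|r_C(y)-r_C(y')|$ is the Euclidean one in each chart.

The metric $d$ is bi-Lipschitz to the uniform distance on $\V$. Hence $b\mapsto\hat b$ is continuous on $\A$, and bounded subsets of $Y$ have relatively compact preimages. So $Y$ is proper. Every ray is a limit of segments lying in charts, and so lies in a chart. With Lemma~\ref{lem:charts}(2), this identifies the Tits boundary of $Y$ with $\Delta$.

Finally, on each $Y_A$ with $v\in A$, the function $y\mapsto y(v)$ is a Busemann function of $v$. These planes cover $Y$ and are connected through overlaps, by Lemma~\ref{lem:charts}. So $y\mapsto y(v)$ is a Busemann function of $Y$. It depends continuously on $v$, so the cone topology on the compact space $\V$ is the given one.
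\end{proof}

\section{Connected panels}\label{s:conn}

We now assume that case (2) of Proposition~\ref{pro:panels} holds, and we prove that $\Delta$ is Moufang. By Theorem~\ref{thm:polygons}(3), this completes the proof of Theorem~\ref{thm:D}.

We recall the structure of rank one groups. For $x\in\Pi_w$, the nilradical $N_{w,x}$ of the stabilizer of $x$ in $H_w$ acts simply transitively on $\Pi_w\setminus\{x\}$. The stabilizer is the semidirect product of $N_{w,x}$ with the stabilizer of a second point. The latter is the direct product of a compact group and a group of \emph{dilations} isomorphic to $\R$. Perspectivities conjugate the groups $H_w$ to one another, and so respect nilradicals and dilations. By \eqref{eq:two}, they multiply the functions $\delta$ by constants.

\subsection{Unipotent projectivities}

\begin{prop}\label{pro:unipotent}
Let $u,w,w'$ be distinct neighbours of $x$. Let $L,L'$ be at distance $m-1$ from $x$, with both geodesics from $x$ passing through $u$. Put $\pi=[L,w]\circ[w',L]$ and $\pi'=[L',w]\circ[w',L']$. Then $\pi'\pi^{-1}\in N_{w,x}$.
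\end{prop}

\begin{proof}
For $a\in\Pi_{w'}\setminus\{x\}$, let $A(a)$ be the apartment containing the path $L,\dots,u,x,w',a$. Let $B(a)$ be the apartment which contains $w$ and the half of $A(a)$ starting with $x,u$. It contains $\pi(a)$. Define $A'(a)$ and $B'(a)$ likewise from $L'$.

All these apartments contain $\{x,u\}$. We identify their planes by the values of positions on this chamber, and write $D_p$ for the distance between the positions corresponding to a point $p$. Number the vertices so that $u$, $x$, $w'$ (or $w$) and $a$ have directions $e_{-1}$, $e_0$, $e_1$ and $e_2$. The affine function $\ell=2b(x)-c\,b(w')$ is the same on all $A(a)$ and $A'(a)$. On all $B(a)$ and $B'(a)$, the function $2b(x)-c\,b(w)$ equals $\ell$ plus a fixed constant. The slope of $\ell$ is negative along $e_{-1}$ and positive along $e_2$.

By Lemma~\ref{lem:fold}(3), there is a half-plane $\Omega$, independent of $a$ and invariant under translation along $e_0$, on which
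$$D_p(A(a),B(a))=D_p(A'(a),B'(a))=0.$$
Fix $p_0\in\Omega$ and $a_0\in\Pi_{w'}\setminus\{x\}$, and let $a\to x$, so that $\delta_{w',x}(a_0,a)\to\infty$. Define $t$ and $p_1=p_0+te_{-1}$ by
$$\ell(p_1)=-\log\delta_{w',x}(a_0,a).$$
Then $t\to\infty$. The point $p_2=p_1+(t/c)e_2$ lies in $p_0+\R e_0\subset\Omega$. Also $\ell(p_2)=\ell(p_1)+\varepsilon t$ for a constant $\varepsilon>0$.

We claim that each of the following is bounded above, independently of $a$:
\begin{itemize}
\item $D_{p_1}(A(a_0),A'(a_0))$, by Lemma~\ref{lem:fold}(1) for the vertex $u$;
\item $D_{p_1}(A(a),A'(a))$, by Proposition~\ref{pro:triangle}(3), since Lemma~\ref{lem:fold}(3) gives $D_{p_1}(A(a_0),A(a))=D_{p_1}(A'(a_0),A'(a))=0$;
\item $D_{p_2}(A(a),A'(a))$, by Lemma~\ref{lem:fold}(1) for the vertex $a$;
\item $D_{p_2}(B(a),B'(a))$, by Proposition~\ref{pro:triangle}(3), since $p_2\in\Omega$.
\end{itemize}
Lemma~\ref{lem:fold}(2), applied to the chamber $\{w,x\}$, now gives
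$$\delta_{w,x}(\pi a,\pi'a)\leq Ce^{-\varepsilon t}\,\delta_{w',x}(a_0,a).$$

So the element $g=\pi'\pi^{-1}$, which fixes $x$, satisfies $\delta_{w,x}(z,gz)=o(\delta_{w,x}(z_0,z))$ as $z\to x$, where $z_0=\pi a_0$. Write $g=nl$ with $n\in N_{w,x}$ and $lz_0=z_0$. Let $d_j$ be dilations centred at $z_0$ with ratios tending to infinity. Then $d_j^{-1}gd_j\to l$, while the estimate shows that $d_j^{-1}gd_jz\to z$ for every $z$. Hence $l=1$.
\end{proof}

Fix opposite vertices $x,y$. For $w\in\Pi_x$, consider the panels with two marked points
$$S_w=(\Pi_w;\,x,\,s_y(w)),\qquad S_{w^*}=(\Pi_{w^*};\,s_x(w^*),\,y).$$
For $w\neq u$, the perspectivity $p_{w,u}=[w,u^*]$ maps $S_w$ to $S_{u^*}$. Call this family of panels and maps the \emph{system} of $(x,y)$. Its definition is symmetric in $x$ and $y$.

\begin{lemma}\label{lem:system}
Let $y'$ be opposite to $x$, and let $n_w\in N_{w,x}$ send $s_y(w)$ to $s_{y'}(w)$. The maps $n_w$ extend to an isomorphism from the system of $(x,y)$ to that of $(x,y')$.
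\end{lemma}

\begin{proof}
Let $L=[x,y]u$ and $L'=[x,y']u$. We must show that $[w,L']\circ n_w\circ[L,w]$ does not depend on $w\neq u$. In the notation of Proposition~\ref{pro:unipotent}, this means that $n_w\pi=\pi'n_{w'}$. Both sides lie in $N_{w,x}\,\pi$, and both send $s_y(w')$ to $s_{y'}(w)$. So they are equal.
\end{proof}

Fix also $\infty\in\Pi_x$. For distinct $u,w\in\Pi_x\setminus\{\infty\}$, put
$$\theta(u,w)=p_{w,\infty}\circ p_{w,u}^{-1}\circ p_{\infty,u}\colon S_\infty\to S_{\infty^*}.$$
Let $J\leq H_{\infty^*}$ and $J'\leq H_\infty$ be the stabilizers of the marked points.

\begin{lemma}\label{lem:theta}
For each $h\in H_x$ fixing $\infty$, there are $j\in J$ and $j'\in J'$ such that
\begin{equation}\label{eq:theta}
\theta(hu,hw)=j\,\theta(u,w)\,j'^{-1}\qquad\text{for all }u,w.
\end{equation}
If $h\in N_{x,\infty}$, we can take $j=1$ and $j'=1$.
\end{lemma}

\begin{proof}
The triples $(h,j,j')$ satisfying \eqref{eq:theta} form a closed subgroup $B$ of $(H_x)_\infty\times J\times J'$. Let $h\in P_x$ be given by a chain $x,y_1,x_1,\dots,y_k,x$. Apply Lemma~\ref{lem:system} to the successive pairs $(x,y),(x,y_1),(x_1,y_1),\dots,(x,y_k),(x,y)$. We obtain an automorphism of the system of $(x,y)$ which permutes the indices by $h$. So every $h\in(P_x)_\infty$ lifts to $B$.

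The group $B$ contains $(1,d,d')$ for corresponding dilations $d,d'$. So we can choose lifts with $j'$ in the compact factor of $J'$. Then \eqref{eq:theta} shows that $j$ is bounded when $h$ is. By Lemma~\ref{lem:dense}, every $h\in(H_x)_\infty$ lifts.

Let $(n,j,j')\in B$ with $n\in N_{x,\infty}$, and let $t\in B$ lift a dilation which contracts $N_{x,\infty}$. Since $J$ and $J'$ are compact modulo their centres, a subsequence of $t^k(n,j,j')t^{-k}$ converges to $(1,j,j')$. Hence $(n,1,1)\in B$.
\end{proof}

We need one topological fact. Let $\Op_C$ be the set of chambers opposite to a chamber $C$.

\begin{lemma}\label{lem:access}
Let $U$ be a neighbourhood of a chamber $C$. Every chamber close enough to $C$ is joined to $C$ by a gallery of length at most $2m$ inside $U$. Moreover, any two chambers of $\Op_C$ are joined by a gallery inside $\Op_C$.
\end{lemma}

\begin{proof}
Panels have no isolated points. So there is a non-backtracking path $x_0,\dots,x_{m+1}$, starting with $C$, whose chambers lie in the interior of $U$. If $\{x_0',x_1'\}$ is close to $C$, the geodesic from $x_1'$ to $x_m$ is close to $x_1,\dots,x_m$. This gives the gallery.

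It follows that the gallery components of the open set $\Op_C$ are open. The set $\Op_C$ is parametrized by the non-backtracking paths $x_0,\dots,x_{m+1}$ starting with $C$. So it is an iterated bundle whose fibres are punctured spheres, and it is connected.
\end{proof}

\subsection{Planes and quadrangles}

\begin{prop}\label{pro:four}
If $m\leq4$, then $\Delta$ is Moufang.
\end{prop}

\begin{proof}
Fix a chamber $C=\{x,x'\}$ and $E_0=\{y_0,y_0'\}\in\Op_C$, with $y_0$ opposite to $x$. Put $N=N_{x,x'}$ and $N'=N_{x',x}$. For $E=\{y,y'\}\in\Op_C$, let
$$x,z_1(E),\dots,z_{m-1}(E)=y'\qquad\text{and}\qquad x',z_1'(E),\dots,z'_{m-1}(E)=y$$
be the two geodesics in the apartment of $C$ and $E$. Define $n_E\in N$ by $n_Ez_1(E_0)=z_1(E)$. For $n\in N$, let $E\cdot n\in\Op_C$ be the chamber through $y$ with $n_{E\cdot n}=n_En$. Symmetrically, $N'$ acts on the right, keeping $y'$. By Lemma~\ref{lem:access}, the free product $N*N'$ acts transitively on $\Op_C$.

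We use the system of $(x,y_0)$, with $\infty=x'$. The group $\Lambda=\prod_{w\in\Pi_x}N_{w,x}$ acts on the vertices at distance $2$ from $x$. So does $N$: let $\tilde n$ be the identity on $\Pi_\infty$, and $p_{nw,\infty}^{-1}\circ p_{w,\infty}$ on $\Pi_w$ for $w\neq\infty$. This action normalizes $\Lambda$ and preserves the image of $s_{y_0}$.

For $u\neq\infty$, define a homomorphism $\iota_u\colon N'\to\Lambda$ as follows. The $u$-component of $\iota_u(n')$ is trivial, and for $w\neq u$ its $w$-component is the conjugate of $n'$ by $p_{w,u}^{-1}\circ p_{\infty,u}$. Lemma~\ref{lem:theta} says that
\begin{equation}\label{eq:iota}
\tilde n\,\iota_u(n')\,\tilde n^{-1}=\iota_{nu}(n').
\end{equation}

For $y$ opposite to $x$, define $\lambda_y\in\Lambda$ by $\lambda_ys_{y_0}=s_y$. Put $\Phi(E)=\lambda_y\tilde n_E\in\Lambda\rtimes N$. Clearly $\Phi(E\cdot n)=\Phi(E)\tilde n$. By Lemma~\ref{lem:system}, passing from $E$ to $E\cdot n'$ replaces $\lambda_y$ by $\lambda_y\iota_{z_1(E)}(n')$. So by \eqref{eq:iota},
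$$\Phi(E\cdot n')=\Phi(E)\,\iota_{z_1(E_0)}(n').$$
Also $\Phi(E)$ sends $z_i(E_0)$ to $z_i(E)$ for $i=1,2$. Define $\Phi'$ in the same way, exchanging $x$ and $x'$.

The pair $(\Phi,\Phi')(E)$ determines the path $z_2',z_1',x',x,z_1,z_2$. Its length is $5\geq m+1$, so it determines $E$. Thus $(\Phi,\Phi')$ identifies $\Op_C$ with a quotient group $Q$ of $N*N'$, and the right action becomes right multiplication.

Left multiplication by $q\in Q$ commutes with the right action. So $z_i(qE)$ depends only on $z_i(E)$ when $i=m-1$. The same holds for $i=1,2$ by means of $\Phi$, and similarly for the $z_i'$. As $m\leq4$, this covers all $i$. Every vertex and every chamber lies in an apartment through $C$. So $q$ defines an automorphism of $\Delta$ fixing $C$.

Let $q$ be the image of $n\in N$. It fixes $y_0$, and hence the geodesic $x,x',z_1'(E_0),\dots,y_0$. Its $\Phi'$-component lies in the product of nilradicals and is trivial at $z_1'(E_0)$. So $q$ fixes pointwise the panels of $x'$ and of $z_1'(E_0)$. It acts on $\Pi_w$ by $\tilde n$ for $w\in\Pi_x\setminus\{x'\}$, and it commutes with perspectivities. So it also fixes pointwise the panel of $\infty^*=z'_{m-2}(E_0)$. These are all the interior vertices of the geodesic. Since $q$ acts as $n$ on $\Pi_x$, these automorphisms are transitive on the apartments containing the geodesic. Every geodesic of length $m$ arises in this way.
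\end{proof}

\subsection{Hexagons}

By Theorem~\ref{thm:polygons}(1), the remaining case is $m=6$, with panels of dimension $p\in\{1,2,4\}$. The spaces $Z$ are then real hyperbolic. So each $R_x$ is equivalent to $\kappa_x\log\rho$, where $\rho$ is the chordal metric of the sphere. The number $\kappa_x>0$ only depends on the type of $x$. The set $\Pi_w\setminus\{x\}$ is a Euclidean space with translation group $N_{w,x}$, and $\delta_{w,x}$ is the $\kappa_w$-th power of its distance.

Call the vertices of one type \emph{points} and the others \emph{lines}. We choose the names so that $\kappa_{\rm point}\leq\kappa_{\rm line}$, and we put $\nu=2/\kappa_{\rm line}$.

\begin{lemma}\label{lem:montel}
The functions $y\mapsto e^{\nu G(z,y)}$ on the set of points, where $z$ is a point, span a finite dimensional space $V$.
\end{lemma}

\begin{proof}
The kernel $\rho^2$ has finite rank. So for each line $L$, the functions $e^{\nu R_L(\cdot,v)}$ span a finite dimensional space $V_L$. If $z$ is at distance $5$ from $L$, then $e^{\nu G(z,\cdot)}$ restricts to an element of $V_L$, by \eqref{eq:one}. Otherwise it vanishes on $\Pi_L$.

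Fix a line $w$. For $L$ opposite to $w$, equation \eqref{eq:two} shows that $V_L$ consists of the functions $e^{-\nu\tau_{L,w}(y)}\psi([L,w]y)$ with $\psi\in V_w$. Bounded subsets of $V_w$ are equicontinuous. By compactness, the unit ball of $V$ for the uniform norm is therefore equicontinuous along all the panels $\Pi_L$, with a common modulus. By Lemma~\ref{lem:access}, it is equicontinuous. So it is precompact, and $\dim V<\infty$.
\end{proof}

\begin{prop}\label{pro:six}
Every point $x$ is regular. Hence $\Delta$ is Moufang.
\end{prop}

\begin{proof}
Let $y_0$ be opposite to $x$, and let $\infty\in\Pi_x$. Identify $\Pi_x\setminus\{\infty\}$ with $\R^p$. Using $p_{w,\infty}$ in the system of $(x,y_0)$, identify each $\Pi_w\setminus\{x\}$, $w\neq\infty$, with one Euclidean vector space, whose origin corresponds to $s_{y_0}(w)$. For $y$ opposite to $x$, we can then view $s_y$ as a continuous map $\R^p\to\R^p$. Let $M$ be the span of the coordinate functions of all these maps.

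By \eqref{eq:one}, for $z\in\Pi_w\setminus\{x\}$ the ratio $e^{\nu G(z,y)}/e^{\nu G(x,y)}$ is a positive multiple of $|z-s_y(w)|^2$, with a factor independent of $y$. Take differences over $z$ and apply Lemma~\ref{lem:montel}. We see that the coordinates of $s_y(w)$, as functions of $y$, lie in a finite dimensional space independent of $w$. Hence $\dim M<\infty$.

By Lemma~\ref{lem:access}, any $y$ is joined to $y_0$ by a sequence of points opposite to $x$, consecutive ones lying on a common line. By Lemma~\ref{lem:system}, each step adds to $s_y$ a constant or a map $w\mapsto\theta(u,w)v$, extended by $0$ at $u$. Conversely, all these maps are of the form $s_y$. So $M$ is spanned by the constants and the matrix coefficients of the $\theta(u,\cdot)$.

By Lemma~\ref{lem:theta}, $M$ is invariant under the translations and dilations of $\R^p$. A finite dimensional translation invariant space of continuous functions consists of exponential polynomials. Its finite set of exponents is here invariant under dilations. So $M$ consists of polynomials.

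Apply \eqref{eq:three} to $\infty$ and to $u$. It shows that in our identification
$$\delta_{w,x}(a,a')=\lambda\,e^{cR_x(w,\infty)}\,|a-a'|^{\kappa_{\rm line}}$$
for a constant $\lambda$, and that $|\theta(u,w)v|$ is proportional to $|w-u|^\alpha$, where
$$\alpha=c\,\kappa_{\rm point}/\kappa_{\rm line}\leq\sqrt3.$$
A polynomial map with such a norm is affine, and $\alpha=1$. Thus every $s_y$ is affine.

Now suppose that $s_y$ and $s_{y_0}$ agree at two neighbours of $x$, and take one of them as $\infty$. By continuity, $\delta_{w,x}(s_y(w),s_{y_0}(w))\to0$ as $w\to\infty$. This means that $|s_y(w)|=o(|w|)$, so the affine map $s_y$ is constant. It vanishes at the second neighbour, so $s_y=s_{y_0}$. Hence $x$ is regular, and Theorem~\ref{thm:polygons}(2) applies.
\end{proof}

\section{Isometry groups}\label{s:isom}

Let $X$ be as in Theorem~\ref{thm:A}, and let $Y$ be the model space obtained from the Gromov product of Proposition~\ref{pro:cat0}. It remains to transfer the action of $\Isom(X)$.

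\begin{prop}\label{pro:psi}
After rescaling $Y$, the group $\Isom(X)$ acts on $Y$ by isometries, and there is a continuous, proper, equivariant map $\Psi\colon\F\to Y$ with the following properties. For each $f\in\F$, the map $a\mapsto\Psi(f(\cdot+a))$ is an isometry onto a flat with the same boundary as $f$. Any two points of $Y$ lie in such a flat.
\end{prop}

\begin{proof}
An isometry $\gamma$ acts on functions on $\V$ by $(\gamma\beta)(\gamma v)=\beta(v)-b_v(\gamma^{-1}o)$. The same formula defines an action on $\A$, for which $\F\to\A$ is equivariant. By Proposition~\ref{pro:cat0}, it is enough to define $\Psi$ on $\A$. If the panels are totally disconnected, take $\Psi(b)=\hat b$ and apply Theorem~\ref{thm:td}.

Otherwise $Y$ is a symmetric space, on which $\Isom(X)$ acts by Theorem~\ref{thm:leeb}. It gives a second Gromov product $(G',R')$ on $\Delta$. The group $H_x$ only depends on the compact polygon. So by Proposition~\ref{pro:panels}, $R'_x$ is equivalent to $k_xR_x$, where $k_x>0$ only depends on the type of $x$.

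We claim that $k_x=k_w$ for adjacent $x,w$. Take distinct $w,w',u,u'\in\Pi_x$, and a vertex $y$ opposite to $x$. By \eqref{eq:three}, the projectivity along the chain $w,u^*,w',u'^*,w$ multiplies $\delta_{w,x}$ by $e^{c\chi}$, where
$$\chi=R_x(w',u)-R_x(w,u)+R_x(w,u')-R_x(w',u').$$
It therefore multiplies $\delta'_{w,x}$ both by $e^{ck_w\chi}$ and by $e^{ck_x\chi}$. Since $\chi$ is not identically zero, the claim follows.

Rescale $Y$ so that $k_x=1$. Then $\delta'_{x,v}=e^{-\eta(x,v)}\delta_{x,v}$ for a continuous function $\eta$. To a position $b$ on a numbered apartment, associate the position $b'$ for $(G',R')$ which satisfies
$$2b'(v)-c\,b'(x)=2b(v)-c\,b(x)+\eta(x,v)\qquad\text{for }\{x,v\}=\{x_0,x_1\}.$$
These two equations have a unique solution, as $c<2$. They say that the quantity $h$ of Lemma~\ref{lem:fold} is the same for both Gromov products, and $h$ does not depend on how Busemann functions are normalized. So $b\mapsto b'$ is an equivariant homeomorphism which commutes with translations.

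In $Y$, each apartment bounds a unique flat. So by Proposition~\ref{pro:cat0} for $Y$, the positions $b'$ correspond homeomorphically to the parametrized flats. Let $\Psi(b)$ be the origin of the flat of $b'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The first assertion is Theorem~\ref{thm:D}. The group $\Isom(X)$ acts continuously and properly on $\F$. The map $\Psi$ is continuous, proper, onto and equivariant. So the action on $Y$ is continuous and proper. It extends the action on $\Delta$, since $\Psi$ preserves the boundaries of flats.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The map $\F\to X$ is proper, so $\Gamma$ acts cocompactly on $\F$. Hence it acts geometrically on $Y$. Since $\Psi$ is proper and equivariant, there is $C$ such that $\Psi(f)=\gamma y$ implies $d_X(f(0),\gamma o)\leq C$. Given $\gamma$, choose $f\in\F$ and $a\in\R^2$ with $\Psi(f)=y$ and $\Psi(f(\cdot+a))=\gamma y$. Then $d_Y(y,\gamma y)=|a|=d_X(f(0),f(a))$. This differs from $d_X(o,\gamma o)$ by at most $2C$.
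\end{proof}

\begin{thebibliography}{GKVW12}

\bibitem[Bey21]{Beyrer} J.~Beyrer, \emph{Cross ratios on boundaries of symmetric spaces and Euclidean buildings}, Transform. Groups 26 (2021).

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BS87]{BS} K.~Burns and R.~Spatzier, \emph{On topological Tits buildings and their classification}, Publ. Math. IH\'ES 65 (1987).

\bibitem[CCMT15]{CCMT} P.-E.~Caprace, Y.~Cornulier, N.~Monod and R.~Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

\bibitem[CM15]{CM} P.-E.~Caprace and N.~Monod, \emph{An indiscrete Bieberbach theorem: from amenable CAT(0) groups to Tits buildings}, J. \'Ec. polytech. Math. 2 (2015).

\bibitem[CD14]{CD} M.~Carette and D.~Dreesen, \emph{Locally compact convergence groups and $n$-transitive actions}, Math. Z. 278 (2014).

\bibitem[CLS26a]{CLSa} N.~Cavallucci, A.~Lytchak and S.~Stadler, \emph{Rank rigidity for Hadamard spaces}, arXiv:2612.31289.

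\bibitem[CLS26b]{CLSb} N.~Cavallucci, A.~Lytchak and S.~Stadler, \emph{Rank rigidity at infinity}, arXiv:2612.35211.

\bibitem[Dre84]{Dress} A.~Dress, \emph{Trees, tight extensions of metric spaces, and the cohomological dimension of certain groups}, Adv. Math. 53 (1984).

\bibitem[DT98]{DT} A.~Dress and W.~Terhalle, \emph{The tree of life and other affine buildings}, Proceedings of the ICM, Berlin, 1998.

\bibitem[GKVW12]{GKVW} T.~Grundh\"ofer, L.~Kramer, H.~Van Maldeghem and R.~M.~Weiss, \emph{Compact totally disconnected Moufang buildings}, Tohoku Math. J. 64 (2012).

\bibitem[Isb64]{Isbell} J.~Isbell, \emph{Six theorems about injective metric spaces}, Comment. Math. Helv. 39 (1964).

\bibitem[Kna88]{Knarr88} N.~Knarr, \emph{Projectivities of generalized polygons}, Ars Combin. 25B (1988).

\bibitem[Kna90]{Knarr90} N.~Knarr, \emph{The nonexistence of certain topological polygons}, Forum Math. 2 (1990).

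\bibitem[Lee00]{Leeb} B.~Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften 326, 2000.

\bibitem[MP14]{MonodPy} N.~Monod and P.~Py, \emph{An exotic deformation of the hyperbolic space}, Amer. J. Math. 136 (2014).

\bibitem[Par00]{Parreau} A.~Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262, 2000.

\bibitem[Ron80]{Ronan} M.~Ronan, \emph{A geometric characterization of Moufang hexagons}, Invent. Math. 57 (1980).

\bibitem[Sal+95]{Salzmann} H.~Salzmann, D.~Betten, T.~Grundh\"ofer, H.~H\"ahl, R.~L\"owen and M.~Stroppel, \emph{Compact projective planes}, de Gruyter, 1995.

\bibitem[SVM11]{SVM} K.~Struyve and H.~Van Maldeghem, \emph{Two-dimensional affine $\R$-buildings defined by generalized polygons with non-discrete valuation}, Pure Appl. Math. Q. 7 (2011).

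\bibitem[Tho92]{Thorbergsson} G.~Thorbergsson, \emph{Clifford algebras and polar planes}, Duke Math. J. 67 (1992).

\bibitem[Tit86]{Tits86} J.~Tits, \emph{Immeubles de type affine}, Lecture Notes in Math. 1181, Springer, 1986.

\bibitem[VM98]{VM} H.~Van Maldeghem, \emph{Generalized polygons}, Birkh\"auser, 1998.

\end{thebibliography}

\end{document}
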